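\documentclass[10pt,a4paper,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\SL{{\sf SL}}
\def\SOL{{\sf Sol}}
\def\Euc{{\sf Euc}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ee}{\mathbf{e}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{On cohomology free actions of abelian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct real-analytic cohomology free actions of $\R^2$ and $\Z^3$ with
positive entropy. In particular, cohomology free abelian actions and globally
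hypoelliptic systems of commuting vector fields are not confined to nilmanifolds.
\end{abstract}

\maketitle

\section{Introduction}
For a Diophantine linear flow on a torus, every smooth function is, up to a
constant, the derivative of a smooth function along the flow. Katok conjectured
that this property characterizes such flows (see \cite{Hur}). Greenfield and
Wallach \cite{GW} had made the same conjecture for globally hypoelliptic vector
fields, and the two hypotheses are equivalent \cite{CC,For}. This paper concerns
the corresponding problem for $\R^k$ and $\Z^k$.

Let one of these groups act smoothly on a closed connected manifold $M$. Write
$D_1,\dots,D_k$ for the generating vector fields in the case of $\R^k$, and for the
operators $\varphi\mapsto\varphi\circ f_i-\varphi$ in the case of $\Z^k$ with
generators $f_1,\dots,f_k$. The cohomology of the action is that of the complex
\begin{equation}\label{complex}
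\Lambda^*(\R^k)^*\otimes C^\infty(M),\qquad
d(\omega\otimes\varphi)=\sum_i(\varepsilon^i\wedge\omega)\otimes D_i\varphi,
\end{equation}
where $(\varepsilon^i)$ is the standard basis of $(\R^k)^*$. The action is
\textbf{\textit{cohomology free}} if the inclusion of the forms with constant
coefficients induces an isomorphism in every degree. The generators form a
\textbf{\textit{globally hypoelliptic system}} if a distribution $u$ is smooth
whenever $D_1u,\dots,D_ku$ are smooth. For flows, these are the notions of Katok
and of Greenfield--Wallach respectively.

We begin with an example on a torus.

\begin{theorem}\label{torus}
There is a real-analytic volume preserving action of $\Z^3$ on $\T^5$ which is
cohomology free and has an element of positive entropy. It is not topologically
conjugate to an action by affine maps.
\end{theorem}

The known results for flows go in the direction of rigidity. F.~and
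J.~Rodriguez Hertz \cite{RR} show that a cohomology free flow fibers over a
Diophantine flow on a torus of dimension $b_1(M)$. The conjecture was proved in
dimension three by Forni \cite{For}, Kocsard \cite{Koc} and Matsumoto \cite{Mat},
for homogeneous flows by Flaminio, Forni and Rodriguez Hertz \cite{FFR}, and for
flows on nilmanifolds by Sandfeldt \cite{San}. See \cite{LS} for diffeomorphisms of
low-dimensional tori.

For $k\geq2$ tori no longer suffice, since Cygan and Richardson \cite{CR} found
globally hypoelliptic systems on two-step nilmanifolds. Damjanovi\'c \cite{Dam}
studied a condition which implies hypoellipticity of the system, namely global
hypoellipticity of the orbitwise Laplacian $\sum D_i^2$, and related it to the
cohomology in degrees $1$ and $k$. Damjanovi\'c, Tanis and Wang \cite{DTW}
conjecture that homogeneous actions satisfying this condition exist only on
nilmanifolds. Among solvmanifolds, they prove this for $\R^2$-actions with a
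quasi-unipotent generator. On the hyperbolic side, the standard higher rank Anosov
actions have constant cohomology in degree one \cite{KS}. They are far from
cohomology free, because their compact orbits make the top degree infinite
dimensional.

This leaves the higher rank problem under the two original hypotheses: must a
cohomology free $\R^k$-action, or one generated by a globally hypoelliptic system,
be finitely covered by a homogeneous action on a nilmanifold? Must it at least have
zero entropy? Both answers are negative, in every rank $k\geq2$.

\begin{theorem}\label{main}
Let $k\geq2$ and $n\geq k+3$. There are a compact solvmanifold
$M=\Gamma\backslash G$ of dimension $n$ and a locally free homogeneous action of
$\R^k$ on $M$ such that:
\begin{enumerate}
\item the action is cohomology free and its generators form a globally
hypoelliptic system;
\item its only invariant distributions are the multiples of the volume, and so it
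is minimal and uniquely ergodic;
\item every element outside a hyperplane of $\R^k$ has positive entropy;
\item $\pi_1(M)$ is not virtually nilpotent.
\end{enumerate}
For $k=2$ and $n=5$ the action is free.
\end{theorem}

The cohomological equations are solved with a fixed finite loss of derivatives, and
analytic data have analytic solutions (Remark \ref{tame}). The bound $n\geq k+3$ is
optimal for homogeneous actions (Remark \ref{optimal}).

The five-dimensional example has a unipotent generator. Thus the theorem of
\cite{DTW} on solvmanifolds becomes false when the hypothesis on the Laplacian is
replaced by the two properties in (1). Indeed, in contrast with the case of flows,
these properties are not detected by the hypoellipticity of a single operator:

\begin{theorem}\label{laplacian}
Let $H,X$ generate the action of Theorem \ref{main} for $k=2$, $n=5$. For every
polynomial $P$ in two variables with $P(0,0)=0$, the equation $P(H,X)u=0$ has a
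distribution solution which is not smooth. In particular, the orbitwise Laplacian
is not globally hypoelliptic, whatever the basis of $\R^2$.
\end{theorem}

Our examples therefore do not decide the conjecture of \cite{DTW} as it is stated
there, with the Laplacian, nor the conjecture for flows.

\subsubsection*{Organization of the paper}
Section \ref{equation} collects the facts about cohomological equations on which
the constructions rest. Theorems \ref{main}, \ref{laplacian} and \ref{torus} are
proved in Sections \ref{solv}, \ref{lap} and \ref{salem}.

\section{The cohomological equation on torus bundles}\label{equation}
Functions are complex valued and $\ee(y)=e^{2\pi iy}$. The letters $c,C,\tau$ denote
positive constants which may change from one formula to the next.

Fix a smooth probability volume $\mu$ on $M$, use it to view functions as
distributions, and let $I\varphi$ be the constant function $\int\varphi\,d\mu$. We
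call a continuous operator of $C^\infty(M)$ \emph{admissible} if it has a transpose,
with respect to $\mu$, which is also a continuous operator of $C^\infty(M)$. Such an
operator extends continuously to distributions.

\begin{lemma}\label{koszul}
Consider an action of $\R^k$ or $\Z^k$ preserving $\mu$. Suppose that there are
admissible operators $Q_1,\dots,Q_k$, commuting with all the $D_j$, such that
\begin{equation}\label{identity}
Q_1D_1+\dots+Q_kD_k=1-I.
\end{equation}
Then the action is cohomology free, its generators form a globally hypoelliptic
system, and its invariant distributions are the multiples of $\mu$. It is minimal
and uniquely ergodic.
\end{lemma}

\begin{proof}
We use the usual homotopy of the Koszul complex. Let $\iota_j$ be the contraction by
the $j$-th basis vector and put $K=\sum_j\iota_j\otimes Q_j$. Since
$\varepsilon^i\wedge\iota_j\omega+\iota_j(\varepsilon^i\wedge\omega)
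=\delta_{ij}\omega$, we get $dK+Kd=1-I$. Thus every closed form is cohomologous to
its average. On the other hand $ID_i=0$, so a non-zero constant form is not exact.

By density, (\ref{identity}) holds on distributions, that is,
$u=Iu+\sum Q_iD_iu$. Hence $u$ is smooth if all the $D_iu$ are, and constant if they
all vanish. Finally, a non-empty closed invariant set carries an invariant
probability measure, because the group is abelian. This measure is $\mu$, so the set
is $M$.
\end{proof}

\subsection{Inversion along the fibers}
Suppose that $M\to B$ is a bundle with fiber $\T^r=\R^r/\Z^r$ and transition maps in
$\SL(r,\Z)$. Suppose also that $\mu$ is locally the product of the Haar measure with
a volume on $B$. In a local trivialization we write
$$\varphi(x,t)=\sum_{m\in\Z^r}\varphi_m(t)\,\ee(\langle m,x\rangle).$$
The average along the fibers, $\Pi\varphi=\varphi_0$, is a well defined admissible
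projection of $C^\infty(M)$ onto $C^\infty(B)$.

An operator $S$ of $C^\infty(M)$ is a \emph{multiplier} if in each trivialization it
is given by $(S\varphi)_m=s_m\varphi_m$, where $s_m(t)$ and each of its derivatives
in $t$ are bounded by a polynomial in $|m|$, locally uniformly in $t$. A function is
smooth exactly when its coefficients and all their derivatives decay rapidly in $m$,
locally uniformly in $t$. So a multiplier is continuous. It is admissible, since its
transpose is the multiplier with symbol $s_{-m}$.

\begin{lemma}\label{inverse}
Let $S$ be a multiplier with $s_0=0$, and suppose that
$|s_m(t)|\geq c|m|^{-\tau}$ for $m\neq0$, locally uniformly in $t$. Then there is a
multiplier $S^+$ with
$$SS^+=S^+S=1-\Pi,\qquad S^+\Pi=\Pi S^+=0.$$
It commutes with every operator which commutes with $S$ and $\Pi$.
\end{lemma}

\begin{proof}
Locally, take the symbol $1/s_m$ for $m\neq0$ and $0$ for $m=0$. A derivative of
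$1/s_m$ is a polynomial in the derivatives of $s_m$ divided by a power of $s_m$, so
it is polynomially bounded. Over each open set of $B$, the operator obtained is zero
on the image of $\Pi$ and is the inverse of $S$ on the kernel of $\Pi$. This
description does not involve the trivialization, so the local operators agree on
overlaps. It also gives the last assertion.
\end{proof}

\subsection{Diophantine conditions}\label{dioph}
A vector $h\in\R^d$ is \emph{Diophantine} if $|\langle p,h\rangle|\geq c|p|^{-\tau}$
for all non-zero $p\in\Z^d$. A number $\alpha$ is Diophantine if
$|q\alpha-p|\geq c|q|^{-\tau}$ for all integers $p$ and $q\neq0$. Lemma
\ref{inverse}, with $B$ a point, then inverts on functions of mean zero the field
$\partial_h$ on $\T^d$ and the operator
$\varphi\mapsto\varphi(\cdot+\alpha)-\varphi$ on $\T$.

In our examples the frequencies cannot be chosen freely: they are logarithms of
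algebraic numbers. We shall use the following form of Baker's theorem.

\begin{theorem}[{\cite[Theorem 3.1]{Bak}}]\label{baker}
Let $\ell_1,\ell_2$ be logarithms of non-zero algebraic numbers. There is $\tau>0$
such that, for every $p\in\Z^2$, either $p_1\ell_1+p_2\ell_2=0$ or
$|p_1\ell_1+p_2\ell_2|\geq(2+|p|)^{-\tau}$.
\end{theorem}

\section{The solvable case: proof of Theorem \ref{main}}\label{solv}
The five-dimensional manifold will be the suspension of a Cartan action of $\Z^2$ on
$\T^3$, which carries one of the standard Anosov actions of \cite{KS}. We let a
different copy of $\R^2$ act on it. One generator is a wall of the Weyl chambers,
and the other is the eigendirection which is neutral along this wall. The inversion
of an eigendirection field by Fourier series on the fibers is classical for
hyperbolic torus bundles over the circle, see \cite{GS,DE}. There the functions on
the base remain as obstructions. Here the wall removes them.

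\subsection{The manifold}
The polynomial $x^3+x^2-2x-1$ has no rational root, so it is irreducible over $\Q$.
Its roots satisfy
$$1<\theta_1<2,\qquad -1<\theta_2<0,\qquad -2<\theta_3<-1.$$
They are the eigenvalues of
$$L=\begin{pmatrix}0&1&0\\0&0&1\\1&2&-1\end{pmatrix},$$
with eigenvectors $v_j=(1,\theta_j,\theta_j^2)$. We have $\det L=1$ and
$\det(L+1)=-1$. For $t\in\R^2$ put
$$\chi_j(t)=2t_1\log|\theta_j|+2t_2\log|\theta_j+1|,\qquad
\rho(t)v_j=e^{\chi_j(t)}v_j.$$
Then $\chi_1+\chi_2+\chi_3=0$, and $\rho:\R^2\to\SL(3,\R)$ is a homomorphism with
$\rho(p)=L^{2p_1}(L+1)^{2p_2}\in\SL(3,\Z)$ for $p\in\Z^2$. The kernel of $\chi_1$ is
spanned by
$$h_0=\bigl(\log(\theta_1+1),\,-\log\theta_1\bigr).$$

\begin{lemma}\label{arith}
The form $\chi_1$ is injective on $\Z^2$, the vector $h_0$ is Diophantine, and
$\chi_2(h_0)=-\chi_3(h_0)\neq0$. Moreover $|\langle m,v_j\rangle|\geq c|m|^{-2}$ for
all non-zero $m\in\Z^3$ and all $j$.
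\end{lemma}

\begin{proof}
Both coefficients of $\chi_1$ are positive, while those of $\chi_3$ have opposite
signs. So the two forms are independent and $\chi_3(h_0)\neq0$.

If $\chi_1(p)=0$ with $p\in\Z^2$, then $\theta_1^{2p_1}(\theta_1+1)^{2p_2}=1$. The
same relation holds for the conjugate $\theta_3$. Hence $\chi_3(p)=0$, and $p=0$. In
other words, the two coordinates of $h_0$ are linearly independent over $\Q$, and
Theorem \ref{baker} shows that $h_0$ is Diophantine.

Finally, the three numbers $\langle m,v_j\rangle$ are the conjugates of a non-zero
algebraic integer. Their product has modulus at least one, and each of them has
modulus at most $C|m|$.
\end{proof}

Let $d=n-3\geq k$. Extend $\rho$ and the $\chi_j$ to $\R^d$ by composing with the
projection on the first two coordinates. Let $G=\R^3\rtimes_\rho\R^d$, with the
product
$$(x,t)(x',t')=(x+\rho(t)x',\,t+t').$$
The subgroup $\Gamma=\Z^3\rtimes\Z^d$ is a cocompact lattice. The quotient
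$M=\Gamma\backslash G$ is a $\T^3$-bundle over $\T^d$ as in Section \ref{equation}.
The measure $\mu=dx\,dt$ is invariant under right translations.

\subsection{The action}
The fields
$$X_j=e^{\chi_j(t)}\partial_{v_j}\quad(j=1,2,3),\qquad \partial_h\quad(h\in\R^d),$$
where $\partial_{v_j}$ acts on $x$ and $\partial_h$ on $t$, are left invariant and
descend to $M$. The $X_j$ commute with each other, as do the $\partial_h$, and
$[\partial_h,X_j]=\chi_j(h)X_j$.

There is a Diophantine vector of the form $h_1=(h_0,\eta)\in\R^d$. For $d=2$ this is
Lemma \ref{arith}. For $d>2$, let $p=(p',p'')\in\Z^2\times\Z^{d-2}$ with $p''\neq0$.
The set of $\eta\in[0,1]^{d-2}$ such that
$|\langle p,(h_0,\eta)\rangle|\leq\delta|p|^{-d-1}$ has measure at most
$2\delta|p|^{-d-1}$. For $\delta$ small these sets do not cover the cube, and we
take $\eta$ outside their union. The vectors with $p''=0$ are handled by Lemma
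\ref{arith}.

Since $\dim\ker\chi_1=d-1\geq k-1$, we can complete $h_1$ to a linearly independent
family $h_1,\dots,h_{k-1}$ in $\ker\chi_1$. Let $\fh$ be its span, and put
$$H=\partial_{h_1},\qquad X=X_1,\qquad
\fa=\{\partial_h+bX:\ h\in\fh,\ b\in\R\}.$$
Then $\fa$ is a $k$-dimensional abelian subalgebra of the Lie algebra of $G$. It
defines a locally free action of $\R^k$ on $M$ by right translations.

\begin{proposition}\label{cf}
This action satisfies the hypothesis of Lemma \ref{koszul}.
\end{proposition}

\begin{proof}
The projection $\Pi$ commutes with $\fa$. We treat its kernel and its image
separately.

$\bullet$ \textit{Along the fibers}: the field $X$ is the multiplier with symbol
$$s_m(t)=2\pi i\,e^{\chi_1(t)}\langle m,v_1\rangle.$$
By Lemmas \ref{arith} and \ref{inverse}, there is a multiplier $X^+$ with
$X^+X=1-\Pi$. It commutes with $\fa$, since $\fa$ commutes with $X$ and $\Pi$.

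$\bullet$ \textit{On the base}: the field $H$ induces the Diophantine field
$\partial_{h_1}$ on $\T^d$. Let $R$ be its inverse on functions of mean zero,
extended by zero on constants. Then $R\Pi$ is admissible and $R\Pi H=\Pi-I$. This
operator commutes with every $\partial_h$. It commutes with $X$ too, since $XR\Pi$
and $R\Pi X$ both vanish.

Adding the two identities gives
\begin{equation}\label{explicit}
X^+X+(R\Pi)H=1-I.
\end{equation}
This is (\ref{identity}), with the operator zero attached to each of the remaining
generators.
\end{proof}

This proves assertions (1) and (2) of Theorem \ref{main}. The next proposition
contains the others.

\begin{proposition}
The time-one map of $Y=\partial_h+bX\in\fa$ has entropy $|\chi_2(h)|$ with respect
to $\mu$, and $\chi_2$ is not identically zero on $\fh$. The group $\pi_1(M)=\Gamma$
is not virtually nilpotent. If $k=d=2$, the action is free.
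\end{proposition}

\begin{proof}
In a left invariant frame, the derivative of the time-one map is the constant matrix
$\Ad(\exp(-Y))$. It has the eigenvalues $e^{-\chi_j(h)}$ on the ideal $\R^3$ and acts
trivially on the quotient by this ideal. Since $\chi_1(h)=0$, the Lyapunov exponents
are $\chi_2(h)$, $-\chi_2(h)$ and zeros. By Pesin's formula \cite{Pes}, the entropy
of a smooth volume preserving diffeomorphism is the integral of the sum of its
positive exponents, which here is $|\chi_2(h)|$. Also
$\chi_2(h_1)=\chi_2(h_0)\neq0$.

A subgroup of finite index in $\Gamma$ contains $N\Z^3\rtimes N\Z^d$ for some
$N\geq1$. Taking the commutator with $(0,(N,0,\dots,0))$ acts on $N\Z^3$ as
$L^{2N}-1$. This map is injective, so the subgroup is not nilpotent.

Now let $k=d=2$, and suppose that $\exp(aH+bX)$ fixes the class of $g=(x,t)$. Then
$g\exp(aH+bX)g^{-1}\in\Gamma$. Its projection $ah_0$ to $\R^2$ lies in
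$\Z^2\cap\ker\chi_1$, so $a=0$. We are left with $be^{\chi_1(t)}v_1\in\Z^3$, and this
forces $b=0$ because $\theta_1$ is irrational.
\end{proof}

\begin{remark}\label{tame}
In a local trivialization, $X^+$ is the product of $e^{-\chi_1(t)}$ with a
multiplier independent of $t$ whose symbol is $O(|m|^2)$. So it loses at most two
Sobolev derivatives. The operator $R$ loses at most $\tau$, the Diophantine exponent
of $h_1$. Both operators preserve analyticity. Indeed, a function is analytic
exactly when, near each $t$, its Fourier coefficients extend to a common complex
neighborhood and decay exponentially there, and factors of polynomial growth do not
affect this. The same properties hold for the homotopy $K$ of Lemma \ref{koszul}.
\end{remark}

\begin{remark}\label{optimal}
Let $\fa\subset\fg$ define a homogeneous abelian action on a compact quotient by a
lattice. Suppose that $\dim\fg/\fa\leq2$ and that $Y\in\fa$ has positive entropy.
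The map $\Ad(\exp Y)$ has determinant one and is the identity on $\fa$, so it is
hyperbolic on $\fg/\fa$. The action is then Anosov, and the closing lemma of
\cite{KS} gives a compact orbit. This orbit carries an invariant probability measure
other than the volume. That cannot happen for a cohomology free action, where every
function is a constant plus a sum of derivatives along $\fa$. Hence (1) and (3)
require $n\geq k+3$.
\end{remark}

\section{No hypoelliptic operator: proof of Theorem \ref{laplacian}}\label{lap}
We keep the notation of Section \ref{solv}, with $k=d=2$ and $H=\partial_{h_0}$. If
$P$ does not depend on its first variable, then $P(H,X)$ is divisible by $X$. It
annihilates the pull-back of any distribution on $\T^2$, and we are done.

Assume now that $P$ depends on its first variable, and fix $m\in\Z^3\setminus\{0\}$.
As $t_0$ runs over $\R^2$, the number
$$\gamma=2\pi i\,e^{\chi_1(t_0)}\langle m,v_1\rangle$$
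takes infinitely many values. Choose $t_0$ so that $z\mapsto P(-z,-\gamma)$ is not
constant, and let $z$ be one of its roots. Lift functions on $M$ to $\T^3\times\R^2$
and put
\begin{equation}\label{dist}
u(\varphi)=\int_\R\varphi_m(t_0+sh_0)\,e^{-zs}\,ds.
\end{equation}

$\bullet$ \textit{This is a distribution}: for every $N$ and $j=2,3$ we have
$$(X_j^N\varphi)_m(t)=\bigl(2\pi i\,e^{\chi_j(t)}\langle m,v_j\rangle\bigr)^N
\varphi_m(t),$$
and the left side is bounded by $\sup_M|X_j^N\varphi|$. Put
$\sigma=|\chi_2(h_0)|>0$. Since $\chi_3(h_0)=-\chi_2(h_0)$, choosing $j$ according
to the sign of $s$ gives
$$|\varphi_m(t_0+sh_0)|\leq C_N\|\varphi\|_{C^N}\,e^{-N\sigma|s|}.$$
For $N\sigma>|\re z|$, the integral (\ref{dist}) converges and is bounded by a
multiple of $\|\varphi\|_{C^N}$.

$\bullet$ \textit{It solves the equation}: the transpose of $P(H,X)$ is $P(-H,-X)$.
On the $m$-th coefficient along the line $t_0+\R h_0$, the field $H$ acts as $d/ds$
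and $X$ acts as the constant $\gamma$. The previous estimate, applied to the
functions $H^l\varphi$, allows us to integrate by parts. We get
$$u\bigl(P(-H,-X)\varphi\bigr)=P(-z,-\gamma)\,u(\varphi)=0.$$

$\bullet$ \textit{It is not smooth}: for $\psi\in C_c^\infty(\R^2)$, the locally
finite sum
$$\varphi^\psi(x,t)=\sum_{p\in\Z^2}\psi(t+p)\,\ee(\langle m,\rho(p)x\rangle)$$
is $\Gamma$-invariant, and $\|\varphi^\psi\|_{L^1(M)}\leq\|\psi\|_{L^1(\R^2)}$. The
frequencies $\rho(p)^Tm$ are pairwise distinct, because
$\langle\rho(p)^Tm,v_1\rangle=e^{\chi_1(p)}\langle m,v_1\rangle$ and $\chi_1$ is
injective on $\Z^2$. Thus $(\varphi^\psi)_m=\psi$, and $u(\varphi^\psi)$ is a
weighted integral of $\psi$ over a line. This is not bounded by any multiple of
$\|\psi\|_{L^1(\R^2)}$, so $u$ is not a bounded function. \qed

\section{The torus case: proof of Theorem \ref{torus}}\label{salem}
Here the neutral line of Section \ref{solv} is replaced by a plane on which an
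integer matrix acts as an irrational rotation.

\subsection{The action}
The equation $x^4-x^3-x^2-x+1=0$ is equivalent to $x+x^{-1}=(1\pm\sqrt{13})/2$. Its
roots are therefore $\lambda>1$, $\lambda^{-1}$, and two non-real numbers
$\zeta=\ee(\alpha)$ and $\zeta^{-1}$ of modulus one. The field $\Q(\zeta)$ strictly
contains the real field $\Q(\sqrt{13})$, so the polynomial is irreducible. As $\zeta$
is conjugate to $\lambda$, it is not a root of unity. Theorem \ref{baker}, applied to
the logarithms $2\pi i\alpha$ and $\pi i$, shows that $\alpha$ is Diophantine. Put
$$A=\begin{pmatrix}0&1&0&0\\0&0&1&0\\0&0&0&1\\-1&1&1&1\end{pmatrix}\in\SL(4,\Z),
\qquad w=2^{1/4}(1,\zeta,\zeta^2,\zeta^3),$$
so that $Aw=\zeta w$ and $\det(A-1)=-1$. On $\T^5=\T^4\times\T$ define
\begin{align*}
f(x,t)&=(Ax,\ t+\alpha),\\
g_1(x,t)&=\bigl(x+\re(\ee(t)w),\ t\bigr),\\
g_2(x,t)&=\bigl(x+\im(\ee(t)w),\ t\bigr).
\end{align*}
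These analytic diffeomorphisms preserve the Haar measure. They commute, since
$A(\ee(t)w)=\ee(t+\alpha)w$. The entropy of $f$ is $\log\lambda>0$.

Composition with $g_1$ and $g_2$ gives multipliers $U_1$ and $U_2$, with symbols
$\ee(\re z_m(t))$ and $\ee(\im z_m(t))$, where
$z_m(t)=\ee(t)\langle m,w\rangle$. The factor $2^{1/4}$ keeps the circles $z_m(\T)$
away from the Gaussian integers:

\begin{lemma}\label{circles}
For all non-zero $m\in\Z^4$ and all $t$, we have
$\operatorname{dist}(z_m(t),\Z[i])\geq c|m|^{-7}$.
\end{lemma}

\begin{proof}
Let $q(x)=m_1+m_2x+m_3x^2+m_4x^3$ and $b=q(\zeta)q(\zeta^{-1})$. Then $b$ is a
non-zero algebraic integer of $\Q(\sqrt{13})$, its conjugate is
$q(\lambda)q(\lambda^{-1})$, and $|z_m(t)|^2=\sqrt2\,b$. Let $\nu$ be a Gaussian
integer nearest to $z_m(t)$, so that $|z_m(t)|+|\nu|\leq C|m|$. The number
$$\beta=\sqrt2\,b-|\nu|^2$$
is an algebraic integer of the quartic field $\Q(\sqrt2,\sqrt{13})$. It is non-zero
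because $\sqrt2\notin\Q(\sqrt{13})$. Its four conjugates are $O(|m|^2)$ and their
product is a non-zero integer, so $|\beta|\geq c|m|^{-6}$. Therefore
\[
|z_m(t)-\nu|\geq\bigl||z_m(t)|-|\nu|\bigr|
=\frac{|\beta|}{|z_m(t)|+|\nu|}\geq c|m|^{-7}.\qedhere
\]
\end{proof}

\subsection{Cohomology and non-linearity}
Theorem \ref{torus} now follows from the next proposition.

\begin{proposition}
The action generated by $f,g_1,g_2$ satisfies the hypothesis of Lemma \ref{koszul}.
It is not topologically conjugate to an affine action.
\end{proposition}

\begin{proof}
Let $U_0$ be composition with $f$, and let $D_j=U_j-1$ for $j=0,1,2$. These operators
commute with $\Pi$. The multiplier $S=(U_1^{-1}-1)D_1+(U_2^{-1}-1)D_2$ has the symbol
$$s_m=|\ee(\re z_m)-1|^2+|\ee(\im z_m)-1|^2
\geq16\operatorname{dist}(z_m,\Z[i])^2.$$
Thus $s_0=0$, and $s_m\geq c|m|^{-14}$ for $m\neq0$ by Lemma \ref{circles}. Lemma
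\ref{inverse} gives an operator $S^+$ commuting with $U_0,U_1,U_2$.

On functions of $t$, the operator $U_0$ is the rotation by the Diophantine number
$\alpha$. Let $R$ be the inverse of $D_0$ on such functions of mean zero, extended by
zero on constants. Put
$$Q_0=R\Pi,\qquad Q_j=(U_j^{-1}-1)S^+\quad(j=1,2).$$
These admissible operators commute with the $D_j$. For $Q_0$ this uses
$U_j\Pi=\Pi U_j=\Pi$ for $j=1,2$. They satisfy
$$Q_0D_0+Q_1D_1+Q_2D_2=(\Pi-I)+(1-\Pi)=1-I.$$

Suppose that a homeomorphism conjugates the action to an affine one. After composing
with an automorphism of $\T^5$, we may assume that it acts trivially on homology. The
affine generators then have the form
$$f'(x,t)=(Ax+a,\ t+\alpha'),\qquad g_j'(x,t)=(x+b_j,\ t+\beta_j).$$
Now $A-1$ is an automorphism of $\T^4$. So the commutation relations give
$b_1=b_2=0$, and $x\mapsto Ax+a$ has a fixed point $x_0$. The circle
$\{x_0\}\times\T$ is invariant, which contradicts the minimality given by Lemma
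\ref{koszul}.
\end{proof}

\begin{remark}
Let $\SOL$ and $\Euc$ be the connected groups of motions of the Minkowski and
Euclidean planes. The mapping torus of $f$ is the quotient of $\SOL\times\Euc$ by the
lattice $\Z^4\rtimes_A\Z$. Quotients of this kind, built from an integer matrix with
a hyperbolic block and an irrational rotation block, are used by Allout, Belkacem and
Zeghib in \cite{ABZ}. The suspension flow and the fields $F_1=\re(\ee(t)w)$,
$F_2=\im(\ee(t)w)$ generate a homogeneous $\R^3$-action on this manifold. It is also
cohomology free. Indeed, $F_1^2+F_2^2$ is a multiplier with symbol
$-4\pi^2\sqrt2\,b$, in the notation of Lemma \ref{circles}, and $b\geq c|m|^{-2}$.
The suspension flow induces a Diophantine linear flow on the base $\T^2$. The proof
of Proposition \ref{cf} then applies, with $X^+X$ replaced by
$\sum_jF_j(F_1^2+F_2^2)^+F_j$.
\end{remark}

\begin{thebibliography}{99}

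\bibitem{ABZ} S. Allout, A. Belkacem, A. Zeghib, \emph{On closed geodesics in Lorentz
manifolds}, arXiv:2307.16810.

\bibitem{Bak} A. Baker, \emph{Transcendental number theory}, Cambridge University
Press, 1975.

\bibitem{CC} W. Chen, M. Y. Chi, \emph{Hypoelliptic vector fields and almost periodic
motions on the torus $T^n$}, Comm. Partial Differential Equations 25 (2000), 337--354.

\bibitem{CR} J. Cygan, L. Richardson, \emph{Globally hypoelliptic systems of vector
fields on nilmanifolds}, J. Funct. Anal. 77 (1988), 364--371.

\bibitem{Dam} D. Damjanovi\'c, \emph{Actions with globally hypoelliptic leafwise
Laplacian and rigidity}, arXiv:1307.3661.

\bibitem{DTW} D. Damjanovi\'c, J. Tanis, Z. Wang, \emph{On globally hypoelliptic
abelian actions and their existence on homogeneous spaces}, arXiv:2007.00438.

\bibitem{DE} A. Dehghan-Nezhad, A. El Kacimi Alaoui, \emph{\'Equations cohomologiques
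de flots riemanniens et de diff\'eomorphismes d'Anosov}, J. Math. Soc. Japan 59
(2007), 1105--1134.

\bibitem{FFR} L. Flaminio, G. Forni, F. Rodriguez Hertz, \emph{Invariant distributions
for homogeneous flows and affine transformations}, J. Mod. Dyn. 10 (2016), 33--79.

\bibitem{For} G. Forni, \emph{On the Greenfield--Wallach and Katok conjectures},
arXiv:0706.3981.

\bibitem{GS} \'E. Ghys, V. Sergiescu, \emph{Stabilit\'e et conjugaison diff\'erentiable
pour certains feuilletages}, Topology 19 (1980), 179--197.

\bibitem{GW} S. Greenfield, N. Wallach, \emph{Globally hypoelliptic vector fields},
Topology 12 (1973), 247--254.

\bibitem{Hur} S. Hurder, \emph{Problems on rigidity of group actions and cocycles},
Ergodic Theory Dynam. Systems 5 (1985), 473--476.

\bibitem{KS} A. Katok, R. Spatzier, \emph{First cohomology of Anosov actions of higher
rank abelian groups and applications to rigidity}, Publ. Math. IH\'ES 79 (1994),
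131--156.

\bibitem{Koc} A. Kocsard, \emph{Cohomologically rigid vector fields: the Katok
conjecture in dimension 3}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009),
1165--1182.

\bibitem{LS} R. U. Luz, N. M. dos Santos, \emph{Cohomology-free diffeomorphisms of
low-dimension tori}, Ergodic Theory Dynam. Systems 18 (1998), 985--1006.

\bibitem{Mat} S. Matsumoto, \emph{The parameter rigid flows on orientable 3-manifolds},
Contemp. Math. 498 (2009), 135--139.

\bibitem{Pes} Ya. Pesin, \emph{Characteristic Lyapunov exponents and smooth ergodic
theory}, Russian Math. Surveys 32 (1977), no. 4, 55--114.

\bibitem{RR} F. Rodriguez Hertz, J. Rodriguez Hertz, \emph{Cohomology free systems and
the first Betti number}, Discrete Contin. Dyn. Syst. 15 (2006), 193--196.

\bibitem{San} S. Sandfeldt, \emph{Classification of abelian actions with globally
hypoelliptic orbitwise Laplacian I: the Greenfield--Wallach conjecture on
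nilmanifolds}, arXiv:2409.15646.

\end{thebibliography}
\end{document}
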